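\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\n}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\operatorname{av}\!\big(#1\big)}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}
\title[Stable minimal cones in $\R^8$]
{Explicit curvature and topology bounds for stable minimal cones in $\R^8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain numerical $L^6$ and pointwise curvature bounds for the link of a
regular stable minimal hypercone in $\R^8$, with no assumption on its density.
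It follows that the Betti numbers of the link add up to at most $190$, and that
the number of isotopy classes of such links is explicitly bounded. This answers
the quantitative part of a problem in Yau's list.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed embedded minimal hypersurface of the unit sphere
$\Sp^{n+1}$. The cone over $M$ is a minimal hypersurface of $\R^{n+2}$, called a
regular minimal hypercone with link $M$. J.~Simons \cite{si} proved that such a
cone is flat if it is stable and $n\le5$. For $n=6$ the cones over the Clifford
hypersurfaces $\Sp^p\times\Sp^{6-p}$ are stable. They minimize area for $p=2,3$,
but not for $p=1$, by the work of Bombieri-De Giorgi-Giusti \cite{bdg} and
Sim\~oes \cite{sm}. Every area-minimizing hypercone in $\R^8$ is regular and
stable.

Yau \cite[Problem 104]{y} asked for the topological types of the
area-minimizing hypercones in $\R^8$. He recorded Lawson's observation that
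there are finitely many, and that explicit bounds should be obtainable. The
problem also names the missing estimate. Stability alone gives an explicit $L^2$
bound for the second fundamental form $A$ of the link, and similar $L^p$ bounds
up to $p=6$ would control the sum of the Betti numbers.

The integral estimates of Schoen-Simon-Yau \cite{ssy} reach only
$p<4+2/\sqrt3$ in this dimension. Pointwise estimates under an area bound are due
to Schoen-Simon \cite{ss} and, for immersions, to Bellettini \cite{be}. The recent
stable Bernstein theorem in $\R^7$ of Hong-Li-Wang \cite{hlw} removes the area
bound. These results lead to finiteness through blow-up and compactness
arguments (see also \cite{dstv}). To our knowledge they have not produced a
numerical bound for the topology.

Very recently, gap theorems for the first Jacobi eigenvalue near the Clifford
hypersurfaces appeared in \cite{gap,fr}. It is also reported in \cite{fr} that
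Halavati, Lihn and Spolaor have announced, in a research draft, that the two
cones above are the only nonflat \emph{area-minimizing} hypercones in $\R^8$. We
have not seen that draft and do not use it.

In this paper we assume only stability, and we prove the following results.

\begin{thm}\label{A}
Let $M^6\subset\Sp^7$ be the link of a regular stable minimal hypercone in
$\R^8$. Then the density of the cone is less than $5\pi/6$, and
$$\int_M|A|^6<7420\,\Vol(M),\qquad \max_M|A|<10^{15}.$$
\end{thm}

\begin{thm}\label{B}
Let $M$ be as in Theorem \ref{A}. Some linear function restricts to a Morse
function on $M$ with at most $190$ critical points. Hence, over any field,
$$\sum_{i=0}^6b_i(M)\le190.$$
The links of regular stable minimal hypercones in $\R^8$ fall into at most
$2^{10^{118}}$ isotopy classes.
\end{thm}

These theorems supply the explicit bounds asked for in \cite{y}. They do not
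classify the stable cones, and the constants are far from optimal: the known
links have total Betti number $2$ or $4$.

We replace $|A|$ by the curvatures of the largest balls touching $M$ from its two
sides. These are the two-point functions of Andrews \cite{a} and Brendle
\cite{b1,b2}. In \S2 we rederive Brendle's differential inequality, together with
a weighted form of it. Its gradient term acts as a strong Kato inequality, and in
\S4 it carries the Schoen-Simon-Yau method to all $p<4+2\sqrt2$.

The difficulty is that the ball curvatures are not local quantities. They are
large wherever two sheets of $M$ are close, even if $A$ is small there. The main
step, in \S3, is a Hardy type inequality which bounds their $L^2$ norms by
$\frac{13}{10}$ times those of the extreme principal curvatures. The pointwise
estimate is proved in \S5, and the volume and topology are treated in \S6.

\section{Auxiliary functions via tangent balls}

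From now on $M^6\subset\Sp^7\subset\R^8$ is closed, embedded and minimal, and its
cone is stable. Then $M$ is connected \cite{f} and has a unit normal field $\nu$.
Our theorems are trivial for the equator, so we assume that $M$ is not totally
geodesic.

Define $A=(h_{ij})$ by $d\nu=-A$. The position vector satisfies
$\n_i\n_jx=h_{ij}\nu-\delta_{ij}x$, and $\n A=(h_{ijk})$ is symmetric and
trace-free. Let $\la=\la_1\ge\dots\ge\la_6$ be the principal curvatures, with
principal directions $e_1,\dots,e_6$, and put $S=|A|^2$. Integrals are over $M$
unless otherwise indicated, and $\av f$ is the mean value of $f$ on $M$.

By \cite{si} we have
\begin{equation}\label{simons}
\De A=(6-S)A,
\end{equation}
and the stability of the cone is equivalent to
\begin{equation}\label{stab}
\int Sf^2\le\int|\n f|^2+\frac{25}4\int f^2
\end{equation}
for all Lipschitz functions $f$ on $M$.

Let
$$\ka(x)=\sup_{y\in M\setminus\{x\}}q(x,y),\qquad
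q(x,y)=\frac{\ip{\nu(x)}y}{1-\ip xy},$$
and define $\mu$ in the same way with $-\nu$ in place of $\nu$. Linear functions
have mean value zero on $M$, and $M$ lies in no hyperplane. Hence $\ka,\mu>0$.

Take $y=\exp_x(sv)$ with $v\in T_xM$ a unit vector and $|s|$ small. The numerator
and the denominator of $q$ are $s^2$ times smooth functions of $(x,v,s)$. Thus
$q$ extends smoothly across $s=0$, and
\begin{equation}\label{taylor}
q=A(v,v)+\frac s3(\n A)(v,v,v)+O(s^2).
\end{equation}
It follows that $\ka\ge\la\ge0$ and $\mu\ge-\la_6$. It also follows that $\ka$ is
locally the maximum of a family of smooth functions which is bounded in $C^2$. So
$\ka$ is semiconvex, and so are $\mu$ and $\la$.

A semiconvex function $f$ is Lipschitz and has a second order Taylor expansion
almost everywhere. Its distributional Hessian is the sum of the pointwise
Hessian, which is integrable, and a nonnegative singular measure
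\cite[Chapter 6]{eg}. All derivatives below are the pointwise ones. With this
convention,
\begin{equation}\label{parts}
\int\dv(P\n f)\le0
\end{equation}
for every nonnegative symmetric Lipschitz tensor field $P$.

Put
$$X=\ka I-A,\qquad X_i=\ka-\la_i\ge0,\qquad \sigma=\De\ka+(S-6)\ka.$$
Note that $\sum_iX_i=6\ka$. Let $\eta$ be the vector field with
$\eta_i=\ka_i/X_i$ if $X_i>0$ and $\eta_i=0$ otherwise, and let
$Q=\sum_iX_i\eta_i^2$. Part (i) of the next lemma is the stationary, spherical
form of Brendle's inequality \cite{b2}.

\begin{lem}\label{two}
The following hold almost everywhere.

\noindent{\rm(i)} $\n\ka=X\eta$, $\ \sigma\ge2Q$, and $\De\la+(S-6)\la\ge0$.

\noindent{\rm(ii)} Where $\ka>\la$, there are numbers $N_1,\dots,N_6$ such that
\begin{equation}\label{N1}
\sigma=2Q+\sum_iN_i,\qquad \dv\eta=6+|\eta|^2+\sum_i\frac{N_i}{X_i},
\end{equation}
and, for all real $p,p_1,\dots,p_6$,
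\begin{equation}\label{N2}
\sum_ip_i^2N_i\ge-\frac{1+\ka^2+|\eta|^2}2\sum_i(p_i-p)^2X_i.
\end{equation}
\end{lem}

\begin{proof}
Let $x$ be a point where $\ka$ and $\la$ have second order expansions. Suppose
first that $\ka(x)>\la(x)$. By (\ref{taylor}) the supremum is attained at some
$y\ne x$. The function
$$Z(x',y')=\ka(x')(1-\ip{x'}{y'})-\ip{\nu(x')}{y'}$$
is nonnegative on $M\times M$ and vanishes at $(x,y)$. With $d=1-\ip xy$ we have
$\ip\nu y=\ka d$ and
$$0=Z_{x_i}=\ka_id-X_i\ip{e_i}y.$$
Hence $\ip{e_i}y=d\eta_i$, and $|y|=1$ becomes
\begin{equation}\label{d}
\frac2d=1+\ka^2+|\eta|^2.
\end{equation}

Let $w=\ka(x)x+\nu(x)$. Since the $y$-derivatives of $Z$ vanish, $w$ is
orthogonal to $T_yM$. Thus $T_xM=\{x,w\}^\perp$ and $T_yM=\{y,w\}^\perp$. Since
$\ip wx=\ip wy=\ka$, the reflection in $(x-y)^\perp$ fixes $w$, and it exchanges
$x$ and $y$. It therefore sends $\{e_i\}$ to the orthonormal basis
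$f_i=e_i+\eta_i(x-y)$ of $T_yM$. In the corresponding normal coordinates,
\begin{align*}
\sum_iZ_{y_iy_i}&=6\ip wy=\sum_iX_i,\\
Z_{x_iy_i}&=-X_i\ip{e_i+\eta_ix}{f_i}=-X_i,\\
Z_{x_ix_i}&=X_i+dN_i,
\end{align*}
where
\begin{equation}\label{N}
N_i=\ka_{ii}-2X_i\eta_i^2+\sum_kh_{iik}\eta_k-X_i(1+\ka\la_i).
\end{equation}
Evaluating the Hessian of $Z$ on the vectors $(p_ie_i,pf_i)$ and summing over $i$
gives
$$d\sum_ip_i^2N_i+\sum_i(p_i-p)^2X_i\ge0.$$
By (\ref{d}) this is (\ref{N2}).

Summing (\ref{N}) gives the first identity in (\ref{N1}). Differentiating
$X\eta=\n\ka$ gives
$$X_i\n_i\eta_i=\ka_{ii}-X_i\eta_i^2+\sum_kh_{iik}\eta_k
=N_i+X_i(\eta_i^2+1+\ka\la_i),$$
and the second identity follows. The choice $p_i=p=1$ in (\ref{N2}) yields
$\sigma\ge2Q$.

Next, let $V$ be a local unit vector field with $V(x)=e_1$. The vectors
$w_k=\n_kV(x)\perp e_1$ may be prescribed freely. By (\ref{simons}), at $x$,
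\begin{equation}\label{V}
\De\big(A(V,V)\big)=(6-S)\la+\sum_k\Big(4(\n A)(e_1,w_k,e_k)
-2(\la I-A)(w_k,w_k)\Big).
\end{equation}
The function $A(V,V)$ touches $\la$ from below at $x$. Taking all $w_k=0$ proves
the inequality for $\la$.

Finally, suppose that $\ka(x)=\la(x)$. Then $A(V,V)$ also touches $\ka$ from
below, so $\ka_k=h_{11k}$. Since $q\le\ka$ for both signs of $s$ in
(\ref{taylor}), we have $h_{111}=0$. Here $e_1$ may be any unit vector in
$\ker X$, so $\n\ka\perp\ker X$ and $\n\ka=X\eta$. Taking $w_1=\eta$ and the other
$w_k=0$ in (\ref{V}) gives $\De\ka\ge(6-S)\ka+2Q$.
\end{proof}

Now let $K=\ka+\mu$. Denote by $X_i'=\mu+\la_i$ and $\eta'$ the quantities which
belong to $\mu$. Since $X_i+X_i'=K$, the Cauchy-Schwarz inequality gives
$$K_i^2=(X_i\eta_i+X_i'\eta_i')^2\le K\big(X_i\eta_i^2+X_i'\eta_i'^{\,2}\big).$$
Adding the inequalities for $\ka$ and $\mu$, we obtain
\begin{equation}\label{K}
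K\De K+(S-6)K^2\ge2|\n K|^2.
\end{equation}
The corresponding inequality for $|A|$ has the constant $\frac13$ in place of
$2$. Moreover, $0\le\sum_iX_iX_i'=6\ka\mu-S$, so that
\begin{equation}\label{SK}
S\le\frac32K^2.
\end{equation}

\section{A Hardy type inequality}

Inequality (\ref{K}) is homogeneous in $K$, so it cannot determine the size of
$K$. For this we use the term $6$ in $\dv\eta$. Put
$$t=\frac\la\ka\in[0,1],\qquad \vp=\ka-\la=(1-t)\ka.$$
Since $\vp\le X_i\le6\ka$, we have
\begin{equation}\label{Q}
\vp|\eta|^2\le Q,\qquad|\n\ka|^2\le6\ka Q.
\end{equation}

Apply (\ref{parts}) to $\ka$, with $P$ the scalar function
$(1+t)\vp=\ka-\la^2/\ka$. Using
$\ip{\n(\la^2/\ka)}{\n\ka}=|\n\la|^2-\ka^2|\n t|^2$, we get
\begin{align*}
\int(1+t)\vp\sigma\le{}&\int\big((S-6)\ka^2-|\n\ka|^2\big)\\
&-\int\big((S-6)\la^2-|\n\la|^2\big)-\int\ka^2|\n t|^2.
\end{align*}
The first integral on the right is at most $\frac14\int\ka^2$ by (\ref{stab}).
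The second is nonnegative by Lemma \ref{two}(i) and (\ref{parts}). Therefore
\begin{equation}\label{budget}
\int(1+t)\vp\sigma\le\frac14\int\ka^2-\int\ka^2|\n t|^2.
\end{equation}

Next let $P=\vp^2X^{-1}$ on $\{\vp>0\}$ and $P=0$ elsewhere. The smallest
eigenvalue of $X$ is $\vp$. Hence $|P|\le C\vp$ and $|\n P|\le C(|\n\vp|+|\n X|)$
on $\{\vp>0\}$, so $P$ is Lipschitz on $M$. We have $P\n\ka=\vp^2\eta$. Set
$$G=\dv(\vp^2\eta)+(1+t)\vp\sigma.$$
By (\ref{parts}) and (\ref{budget}),
\begin{equation}\label{Gup}
\int G\le\frac14\int\ka^2-\int\ka^2|\n t|^2.
\end{equation}

We now bound $G$ from below. It vanishes almost everywhere on $\{\vp=0\}$. On
$\{\vp>0\}$ we use (\ref{N1}) and $\n\vp=(1-t)\n\ka-\ka\n t$ to write
\begin{equation}\label{G}
G=\vp^2(6+|\eta|^2)+4\vp Q-2\vp\ka\ip\eta{\n t}+\sum_ip_i^2N_i,
\end{equation}
where
$$p_i=\Big((1+t)\vp+\frac{\vp^2}{X_i}\Big)^{1/2}\ge\sqrt\vp.$$
Choose $p=\big((1+t)\vp+\vp^2/\ka\big)^{1/2}=\sqrt{2\vp}$. Then
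$$p_i^2-p^2=\frac{\vp^2\la_i}{\ka X_i},\qquad(p_i+p)^2\ge5\vp,$$
and hence
$$\sum_i(p_i-p)^2X_i\le\frac{\vp^2}5L,\qquad
L=\frac\vp{\ka^2}\sum_i\frac{\la_i^2}{X_i}.$$
Since $X_i\ge\vp$, we have $\ka^2L\le S$. Since
$\sum_i\la_i^2/X_i=\ka^2\sum_iX_i^{-1}-6\ka$, we also have $L\le6$. Thus
(\ref{N2}) gives
$$\sum_ip_i^2N_i\ge-\frac{\vp^2}{10}\big(S+6+6|\eta|^2\big).$$
By Young's inequality and (\ref{Q}),
$2\vp\ka\ip\eta{\n t}\le2\vp Q+\frac12\ka^2|\n t|^2$. Substituting both estimates
into (\ref{G}) yields
\begin{equation}\label{Glow}
G\ge\Big(\frac{27}5-\frac S{10}\Big)\vp^2+2\vp Q-\frac12\ka^2|\n t|^2
\end{equation}
almost everywhere on $M$.

The term with $S$ is controlled by stability. From (\ref{Q}),
$$|\n\vp|^2\le2(1-t)^2|\n\ka|^2+2\ka^2|\n t|^2\le12\vp Q+2\ka^2|\n t|^2.$$
Note that $Q$ is integrable, because $2Q\le\sigma$. So (\ref{stab}) with $f=\vp$
gives
$$\frac1{10}\int S\vp^2\le\frac58\int\vp^2+\frac65\int\vp Q
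+\frac15\int\ka^2|\n t|^2.$$
Together with (\ref{Glow}), this shows
$$\int G\ge\frac{191}{40}\int\vp^2-\frac7{10}\int\ka^2|\n t|^2.$$
Comparing with (\ref{Gup}), we arrive at
$$\int(\ka-\la)^2\le\frac{10}{191}\int\ka^2\le\Big(\frac3{13}\Big)^2\int\ka^2.$$
The same argument applies to $\mu$. The triangle inequality now gives the
following comparison.

\begin{pro}\label{hardy}
On the link of a regular stable minimal hypercone in $\R^8$,
$$\|\ka\|_{L^2}\le\frac{13}{10}\|\la_1\|_{L^2},\qquad
\|\mu\|_{L^2}\le\frac{13}{10}\|\la_6\|_{L^2}.$$
\end{pro}

\section{Integral curvature estimates}

We begin with two classical bounds. From (\ref{simons}), (\ref{stab}) with
$f=|A|$, and the inequality $|\n A|^2\ge\frac43\big|\n|A|\big|^2$ of \cite{ssy},
$$\int|\n A|^2=\int(S-6)S\le\frac34\int|\n A|^2+\frac14\int S.$$
Hence $\int S^2\le7\int S$. With $f=1$ in (\ref{stab}) we obtain
\begin{equation}\label{low}
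\av S\le\frac{25}4,\qquad\av{S^2}\le\frac{175}4.
\end{equation}
Put $m=\av{K^2}$. Since $\la_1^2+\la_6^2\le S$, Proposition \ref{hardy} gives
\begin{equation}\label{m}
\av{\ka^2+\mu^2}\le\frac{169}{16},\qquad m\le\frac{169}8.
\end{equation}

Let $1\le\alpha<1+\sqrt2$. Multiply (\ref{K}) by $K^{2\alpha-2}$, use
(\ref{parts}), and then apply (\ref{stab}) with $f=K^\alpha$. This gives
$$\frac{2\alpha+1}{\alpha^2}\int|\n K^\alpha|^2\le\int(S-6)K^{2\alpha}
\le\int|\n K^\alpha|^2+\frac14\int K^{2\alpha}.$$
Therefore
\begin{equation}\label{ssy}
\int|\n K^\alpha|^2\le c_\alpha\int K^{2\alpha},\qquad
c_\alpha=\frac{\alpha^2}{4(2\alpha+1-\alpha^2)}.
\end{equation}

Choi-Wang \cite{cw} proved that the first nonzero eigenvalue of a closed embedded
minimal hypersurface in $\Sp^{n+1}$ is at least $n/2$. In conjunction with
(\ref{ssy}), it yields
\begin{equation}\label{poin}
\av{K^{2\alpha}}-\av{K^\alpha}^2\le\frac{c_\alpha}3\av{K^{2\alpha}}.
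\end{equation}
Since $c_2=1$, we find
\begin{equation}\label{K4}
\av{|\n K^2|^2}\le\av{K^4}\le\frac32m^2,\qquad\av{(K^2-m)^2}\le\frac12m^2.
\end{equation}
Now (\ref{stab}) with $f=K^2-m$ gives
\begin{equation}\label{tail}
\av{S(K^2-m)^2}\le\Big(\frac32+\frac{25}8\Big)m^2=\frac{37}8m^2.
\end{equation}
These inequalities lead to the integral estimates.

\begin{thm}\label{Lp}
On the link of a regular stable minimal hypercone in $\R^8$,
$$\av{|A|^6}<7420,\qquad\av{|A|^{32/5}}<10^5.$$
\end{thm}

\begin{proof}
For every $c>0$ we have $S^2\le2cS+(S-c)_+^2$. Take $c=\frac32m$. By (\ref{SK}),
$(S-c)_+\le\frac32|K^2-m|$. Hence, by (\ref{low}), (\ref{m}) and (\ref{tail}),
$$\av{S^3}\le3m\av{S^2}+\frac94\cdot\frac{37}8m^2<2773+4644<7420.$$

Next take $\alpha=\frac{11}5$, so that $c_\alpha=\frac{121}{56}$. By (\ref{K4}),
$\av{K^4}<670$. Then (\ref{poin}) and H\"older's inequality give
$$\av{K^{22/5}}\le\frac{168}{47}\av{K^4}^{11/10}<4600.$$
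Using (\ref{SK}), (\ref{stab}) and (\ref{ssy}), we conclude that
$$\av{S^{16/5}}\le\Big(\frac32\Big)^{11/5}\av{SK^{22/5}}
\le\frac52\Big(\frac{25}4+\frac{121}{56}\Big)4600<10^5.\qedhere$$
\end{proof}

\section{Pointwise curvature estimates}

The exponent $32/5$ exceeds the dimension, so a mean value inequality bounds
$S_0=\max_MS$. We use the standard Gaussian argument in order to keep track of
the constant. Let $S(x_0)=S_0$ and $f=S^{16/5}$. By (\ref{simons}),
$\De S\ge2(6-S)S$, and hence
$$\De f\ge\frac{32}5(6-S_0)f.$$

The function $d=1-\ip x{x_0}$ satisfies $\De d=6(1-d)$ and $|\n d|^2\le2d$. For
$s>0$ put
$$a=\frac3{e^{6s}-1}\le\frac1{2s},\qquad\rho=a^3e^{-ad}.$$
Since $a'=-2a^2-6a$, we have
$$\partial_s\rho=\big((2a^2+6a)d-6a-18\big)\rho\ge\De\rho-18\rho.$$
It follows that $I(s)=\int f\rho$ satisfies $I'\ge-\frac{32}5S_0I$. Moreover,
$I(s)\to(2\pi)^3f(x_0)$ as $s\to0$. Evaluating at $s=15/(32S_0)$ gives
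$$(2\pi)^3S_0^{16/5}\le e^3\Big(\frac{16S_0}{15}\Big)^3\int f.$$
As $\big(8e/(15\pi)\big)^3<\frac1{10}$, Theorem \ref{Lp} proves the first
assertion below. The second is a case of Howard's rolling theorem \cite{h}, and
it also follows quickly from \S2.

\begin{thm}\label{sup}
On the link of a regular stable minimal hypercone in $\R^8$,
$$\max_M|A|^{2/5}<10^4\Vol(M),\qquad\max_M\max\{\ka,\mu\}\le\max_M|A|.$$
\end{thm}

\begin{proof}
It remains to prove the second assertion. Suppose that $\ka>\la$ at a maximum
point of $\ka$. In the proof of Lemma \ref{two}, replace the function $\ka$ by its
maximum value, which keeps $Z\ge0$. We obtain (\ref{N2}) with $\eta=0$ and
$N_i=-X_i(1+\ka\la_i)$. The choice $p_i=1/X_i$, $p=1/\ka$ gives
$$6\ka\ge\frac{1+\ka^2}2\Big(\sum_i\frac1{X_i}+\frac6\ka\Big)
\ge\frac{6(1+\ka^2)}\ka,$$
which is impossible. Hence $\max\ka=\max\la_1$, and likewise
$\max\mu=\max(-\la_6)$.
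\end{proof}

\section{Geometric conclusions}

Consider the normal exponential map
$$E:M\times(\R/2\pi\mathbb Z)\to\Sp^7,\qquad
E(x,\theta)=\cos\theta\,x+\sin\theta\,\nu(x).$$
Its Jacobian is $\prod_i|\cos\theta-\la_i\sin\theta|$.

Suppose that $|\theta|<\pi/2$ and $-1/\mu(x)<\tan\theta<1/\ka(x)$. The definitions
of $\ka$ and $\mu$ give $\ip{E(x,\theta)}y<\cos\theta$ for all
$y\in M\setminus\{x\}$. Thus $x$ is the unique point of $M$ nearest to
$E(x,\theta)$, and $E$ is injective on this set. With $\tau=\tan\theta$ we obtain
\begin{equation}\label{fill}
\Vol(\Sp^7)\ge\int_M\int_{-1/\mu}^{1/\ka}
\frac{\prod_i(1-\tau\la_i)}{(1+\tau^2)^4}\,d\tau.
\end{equation}

Put $B=S+4$. If $B\tau^2\le1$, then $|\tau\la_i|\le1$, and $\sum_i\la_i=0$ gives
$$\prod_i(1-\tau\la_i)=\prod_i(1-\tau\la_i)e^{\tau\la_i}
\ge\prod_i(1-\tau^2\la_i^2)\ge1-S\tau^2.$$
For such $\tau$ the integrand in (\ref{fill}) is therefore at least $1-B\tau^2$.

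Let $\tau_0=\min\{1/\ka,B^{-1/2}\}$ and $z=B\tau_0^2\in(0,1]$. Since
$(1-z/3)^{-2}\le(1+z/2)^2\le1+5z/4$, we have
$$\int_0^{\tau_0}(1-B\tau^2)\,d\tau=\tau_0\Big(1-\frac z3\Big)
\ge\Big(\tau_0^{-2}+\frac54B\Big)^{-1/2}\ge\Big(\ka^2+\frac94B\Big)^{-1/2}.$$
The same holds on the other side with $\mu$. By Jensen's inequality, (\ref{low})
and (\ref{m}),
$$\frac{\Vol(\Sp^7)}{\Vol(M)}\ge
2\Big(\frac{169}{32}+\frac94\cdot\frac{41}4\Big)^{-1/2}.$$
We have proved the following.

\begin{pro}\label{vol}
The link of a regular stable minimal hypercone in $\R^8$ satisfies
$$\Vol(M)<2.662\,\Vol(\Sp^7)<87.$$
\end{pro}

\begin{proof}[Proof of Theorem \ref{A}]
The density of the cone is $\Vol(M)/\Vol(\Sp^6)$, and
$\Vol(\Sp^7)/\Vol(\Sp^6)=5\pi/16$. Since $2.662<8/3$, the density is less than
$5\pi/6$. The $L^6$ bound is in Theorem \ref{Lp}. Theorem \ref{sup} and
Proposition \ref{vol} give $\max|A|^{2/5}<10^6$.
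\end{proof}

The $L^6$ estimate controls the topology through the counting argument of
Chern-Lashof \cite{cl}.

\begin{thm}\label{morse}
On the link of a regular stable minimal hypercone in $\R^8$, some linear function
is a Morse function with at most $190$ critical points.
\end{thm}

\begin{proof}
For $v\in\Sp^7$, the points of $E^{-1}(v)$ correspond bijectively to the critical
points of $\ip v\cdot$ on $M$. The Hessian at such a point is
$\sin\theta\,A-\cos\theta\,I$. So $\ip v\cdot$ is a Morse function whenever $v$ is
a regular value of $E$.

The inequality of arithmetic and geometric means gives
$$\prod_i|\cos\theta-\la_i\sin\theta|
\le\Big(\cos^2\theta+\frac S6\sin^2\theta\Big)^3.$$
The integral of the right side over $[0,2\pi]$ is
$$\frac\pi8\Big(5+\frac S2+\frac{S^2}{12}+\frac{5S^3}{216}\Big).$$
By (\ref{low}) and Theorem \ref{Lp}, its mean value on $M$ is less than $72.1$. By
the area formula and Proposition \ref{vol}, the mean value of $\#E^{-1}(v)$ over
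$\Sp^7$ is less than $2.662\times72.1<192$. Hence some regular value has at most
$191$ preimages. This number has the parity of $\chi(M)$, which is even because
$M$ bounds a domain in $\Sp^7$.
\end{proof}

The pointwise estimate makes the finiteness explicit.

\begin{thm}\label{iso}
The links of regular stable minimal hypercones in $\R^8$ fall into at most
$2^{10^{118}}$ isotopy classes in $\Sp^7$.
\end{thm}

\begin{proof}
Let $\cot r=10^{15}$ and $\varepsilon=r/12$. By Theorems \ref{A} and \ref{sup},
every link $M$ has an embedded normal tube of radius $r$. Its signed distance
function $u$ satisfies $\|\n^2u\|\le\cot(r/2)\le2/r$ in operator norm on
$\{|u|\le r/2\}$.

Let $M'$ be another link at Hausdorff distance at most $\varepsilon$ from $M$. We
claim that $M'$ is transverse to the fibres of the tube around $M$. If not, the
normal of $M'$ at some point is orthogonal to $\n u$. Follow this normal geodesic
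for the length $r/4$. At its end point Taylor's formula gives
$|u|\le\varepsilon+r/16$. But that point has distance $r/4$ from $M'$, so
$|u|\ge r/4-\varepsilon$, a contradiction.

The projection $M'\to M$ is thus a covering. The points which maximize $u$ in
their fibres form an open and closed subset of $M'$. Since $M'$ is connected, it
is a normal graph over $M$, and hence isotopic to $M$.

Finally, $\varepsilon>8\cdot10^{-17}$, and a volume comparison shows that a
maximal $\varepsilon/2$-separated subset of $\Sp^7$ has fewer than $10^{118}$
points. The balls of radius $\varepsilon/2$ about these points cover $\Sp^7$. Two
links which meet exactly the same balls are at Hausdorff distance at most
$\varepsilon$, so they are isotopic.
\end{proof}

Theorem \ref{B} follows from Theorems \ref{morse} and \ref{iso} and the Morse
inequalities.

\end{document}
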